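\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem*{oftp}{Organization of this paper}
\newtheorem*{nota}{Notations}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\sS}{\mathscr{S}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
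\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}

\title[Liftings and non-flat loci]{On liftings of abelian varieties with endomorphisms and the non-flat locus of Rapoport--Zink integral models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 11G18, 14G35}
\keywords{Abelian varieties, Shimura varieties, Newton strata, Rapoport--Zink spaces}

\begin{document}

\begin{abstract}
We consider polarized abelian varieties in characteristic $p$ with an action of a simple algebra with positive involution, with no restriction on $p$ or on the Lie algebra. We determine which of them lift to characteristic $0$ up to isogeny. Besides Serre's rationality obstruction there is exactly one more, which occurs for definite quaternion algebras ramified above $p$. For every PEL datum, we also determine which isocrystals occur together with its prime-to-$p$ Tate module. This gives all the $p$-divisible groups on the Rapoport--Zink integral model, whether it is flat or not. For ramified $\mathrm{GU}(2,2)$ with special level, the model turns out to be flat and regular, and its non-neutral basic locus is empty.
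\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the bad reduction of Shimura varieties of PEL type, and especially the points of the special fiber which do not come from characteristic $0$.

We begin with the setting. Let $B$ be a simple $\Q$-algebra with a positive involution $*$. Let $F$ be its center, $F^+\subset F$ the fixed field of $*$, and $d^2=[B:F]$. We say that $B$ is of \emph{type A} if $F\neq F^+$. Otherwise it is of \emph{type C} or of \emph{type D}, according as it is split or non-split at the real places. A \emph{polarized $B$-abelian variety} is a triple $(A,\iota,\lambda)$, where $\iota\colon B\to\End^0(A)$ is a unital homomorphism and $\lambda$ is a $\Q$-polarization whose Rosati involution induces $*$. Its \emph{rank} is the integer $n$ such that $2\dim A=dn[F:\Q]$.

Let $V$ be a skew-hermitian $B$-module over $\Q$, with similitude group $G$ and Hodge cocharacter $\mu$. After a choice of level structures, Rapoport and Zink \cite{RZ} attach to $V$ a moduli scheme $\sS$ of polarized $B$-abelian varieties over a $p$-adic ring of integers. Pappas \cite{Pa} discovered that $\sS$ need not be flat. Oki \cite{Oki} examined the case of $\GU(2,2)$ at a ramified prime. He described two basic Rapoport--Zink spaces, one of which belongs to a non-neutral isocrystal and lives entirely in characteristic $p$. Two general questions arise. Which such local objects really occur on $\sS$? And when can the corresponding abelian varieties be lifted after all, if we allow an isogeny and a change of the datum $V$?

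Let us review what is known. First, consider liftings. Polarized abelian varieties lift by Norman and Oort \cite{NO}, and abelian varieties over $\Fpbar$ have CM liftings up to isogeny by Honda and Tate \cite{Ta}; see \cite{CCO} for refinements. With additional structures, there are lifting theorems by Zink \cite{Zi}, Kottwitz \cite{Ko}, Yu \cite{Yu}, and Kisin, Madapusi and Shin \cite{KMS}. They have hypotheses on the ramification at $p$ or on the Lie algebra, or they start from a point of a flat model. In the other direction, Serre observed that a supersingular elliptic curve does not lift with all its endomorphisms, because its Tate module is not defined over $\Q$.

Second, consider existence. The Newton strata indexed by the neutral acceptable set $B(G,\mu)$ are non-empty by Viehmann and Wedhorn \cite{VW} in unramified PEL cases, by \cite{KMS} for groups which are quasi-split at $p$, and by Zhou \cite{Zh} in tamely ramified cases. These results say nothing about classes outside $B(G,\mu)$, such as the one considered by Oki.

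We answer both questions in this paper.

\subsection{Main results}

Let $(A,\iota,\lambda)$ be a polarized $B$-abelian variety over an algebraically closed field of characteristic $p$. Call a place $w\mid p$ of $F$ \emph{exceptional} if the following hold:
\begin{itemize}
\item $B$ is of type D and is not split at $w$,
\item the local-local part of $A[w^\infty]$ is isogenous to a product of two $B$-stable isotropic $p$-divisible groups, each of height $d[F_w:\Q_p]$.
\end{itemize}

\begin{thm}[Theorem \ref{lift}]\label{i1}
The triple $(A,\iota,\lambda)$ lifts to characteristic $0$ up to isogeny if and only if the following hold:
\begin{enumerate}
\item the index of $B$ divides the rank $n$, that is, the $B$-module $V_\ell A$ is defined over $\Q$,
\item there is no exceptional place.
\end{enumerate}
\end{thm}

Condition (ii) does not follow from (i); see Example \ref{exm}.

\begin{cor}[Corollary \ref{grp}]
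Such a lifting always exists if $B$ is commutative or of type C. A polarized abelian variety with an action of a finite group of order prime to $p$ lifts up to isogeny if and only if the representation on $V_\ell A$ is defined over $\Q$.
\end{cor}

The second result is a local-global principle. Put $\Gamma:=\mathrm{Gal}(\overline\Q/\Q)$, and let $H$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. In type D we may assume by Morita equivalence that $B$ is a quaternion algebra. In this case we use a discriminant $\delta$ and a sign $\epsilon$, which are defined in Section \ref{invD}.

\begin{thm}[Theorems \ref{exAC} and \ref{exD}]\label{i2}
Let $p$ be any prime. Let $N$ be a polarized $B$-isocrystal over $\Fpbar$ with slopes in $[0,1]$, of the same rank as $V$. There is a polarized $B$-abelian variety over $\Fpbar$ whose prime-to-$p$ Tate module is similar to $V\otimes\A_f^p$ and whose isocrystal is similar to $N$ if and only if the following holds.
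\begin{enumerate}
\item In type A, the class $[b]\in B(G_{\Q_p})$ of $N$ satisfies $\kappa_G(b)=\mu^\natural$ in the \emph{global} coinvariants $\pi_1(G)_\Gamma$.
\item In type C, there is no condition.
\item In type D, we have $\delta(N_v)=\delta(V_v)$ for all $v\mid p$. Moreover, if $B\cong H\otimes F$ and the character of $F(\sqrt{\delta(V)})/F$ is trivial on $\A^\times$, then
\[
\prod_{v\mid p}\epsilon(N_v)\prod_{v\nmid p\infty}\epsilon(V_v)=1.
\]
\end{enumerate}
\end{thm}

Thus Mazur's inequality plays no role, and the neutrality at $p$ is replaced by its global counterpart.

\subsection{Results on the Rapoport--Zink integral models}

Now let $p$ be odd, as in \cite{RZ}.

\begin{thm}[Theorem \ref{naive}]
For any PEL datum and any self-dual lattice chain, a point of a Rapoport--Zink space arises from a point of $\sS(\Fpbar)$ if and only if its isocrystal satisfies the condition in Theorem \ref{i2}.
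\end{thm}

We make this explicit for ramified unitary groups. Let $B=F$ be a CM field of degree $2g$, and $n=2m$. Assume that $p$ splits completely in $F^+$ and that the places $v_1,\dots,v_g$ above it ramify in $F$, with uniformizers $\varpi_i$. Take the level given by $\varpi_i$-modular lattices, and let $\{r_i,s_i\}$ with $r_i\geq s_i$ be the signature corresponding to $v_i$. For a point of $\sS(\Fpbar)$, let $\rho_i$ be the rank of $\varpi_i$ on the $v_i$-part of the Lie algebra.

\begin{thm}[Theorem \ref{unit}]\label{i4}
\begin{enumerate}
\item A tuple $(\rho_i)\in\{0,\dots,m\}^g$ occurs if and only if $\sum\rho_i\equiv\sum s_i\bmod 2$.
\item The geometric special fiber of $\sS$ is the disjoint union of $2^{g-1}$ non-empty open and closed subschemes. Up to nilpotents, each of them is the special fiber of the flat model for a hermitian space whose signatures are $\{m,m\}$ or $\{m+1,m-1\}$.
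\item The scheme $\sS$ is topologically flat if and only if $F^+=\Q$ and $r_1-s_1\leq2$.
\end{enumerate}
\end{thm}

Note that the naive local model is never topologically flat in this situation.

\begin{cor}[Corollary \ref{gu22}]\label{i5}
The integral model for $\GU(2,2)$ studied in \cite{Oki} is flat and regular. Its non-neutral basic locus is empty.
\end{cor}

This contradicts the non-emptiness asserted in \cite[Proposition 8.4]{Oki}. In Remark \ref{err} we give an independent check and locate the error. The local results of \cite{Oki} are not affected.

We now outline the proofs. Theorem \ref{i1} cannot be proved by CM liftings, since they may not exist. Instead we put a generic Lagrangian filtration on the isocrystal. The use of generic filtrations is due to Fontaine and Rapoport \cite{FR}; our task is to choose the Hodge type, and to find when no choice works. Theorem \ref{i1} then yields a reciprocity law, which extends the vanishing of the invariant of Kottwitz \cite{Ko} and is related to the signs of Kudla and Rapoport \cite{KR}. For the converse we globalize local tori, following Langlands and Rapoport \cite{LR} and \cite{KMS}. Our tori need not embed in $G$, so we apply Honda--Tate theory directly. The idea of comparing special fibers for different signatures appears in \cite{XZ}.

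\begin{rem}
We state the limits of these results. Theorem \ref{i1} concerns isogeny classes over algebraically closed fields. Theorem \ref{i4} concerns underlying topological spaces, and for the scheme structure in Corollary \ref{i5} we use the local computation in \cite{Oki}. We do not describe the irreducible components of supersingular loci in any new signature.
\end{rem}

\begin{oftp}
Section \ref{s2} collects the linear algebra. In Section \ref{s3} we prove Theorem \ref{i1}, and in Section \ref{s4} the reciprocity law. Theorem \ref{i2} is proved in Section \ref{s5} for types A and C, and in Section \ref{s6} for type D. Section \ref{s7} contains the applications to integral models.
\end{oftp}

\begin{nota}
We write $k$ for an algebraically closed field of characteristic $p$, $K_0$ for $W(k)[1/p]$, and $\sigma$ for its Frobenius. From Section \ref{s4} on, $k=\Fpbar$. We write $\A$ for the ad\`ele ring of $\Q$, and fix an isomorphism $\widehat{\Z}^p(1)\cong\widehat{\Z}^p$. For a quadratic \'etale algebra $M/M^+$, its quadratic character is $\eta_{M/M^+}$.
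\end{nota}

\section{Isocrystals with additional structures}\label{s2}

\subsection{$B$-spaces}

A \emph{$B$-space of rank $n$} over a field $Q$ of characteristic $0$ is a $B\otimes Q$-module, free of rank $dn$ over $F\otimes Q$, with a non-degenerate alternating $Q$-bilinear form $\psi$ such that $\psi(bx,y)=\psi(x,b^*y)$. Two such spaces are \emph{similar} if they become isometric after scaling one form by an element of $Q^\times$. We use the same word over $\A_f^p$.

Over an algebraically closed field $\Omega$, a $B$-space has the form
\begin{equation}\label{mor}
\bigoplus_{\tau\colon F\to\Omega}\Omega^d\otimes W_\tau,\qquad\dim W_\tau=n.
\end{equation}
Its $B$-stable subspaces correspond to families of subspaces of the $W_\tau$. The form $\psi$ induces perfect pairings $W_\tau\times W_{\tau^*}\to\Omega$, where $\tau^*=\tau\circ*$. These pairings are alternating in type C and symmetric in type D. In particular, $n$ is even in type C.

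\subsection{Polarized $B$-isocrystals}

A \emph{polarized $B$-isocrystal of rank $n$} is a $B$-space $N$ of rank $n$ over $K_0$ with a $B$-linear and $\sigma$-linear bijection $\F$ such that $\psi(\F x,\F y)=p\sigma(\psi(x,y))$. We always assume that the slopes lie in $[0,1]$. The covariant rational Dieudonn\'e module $N(A)$ of a polarized $B$-abelian variety is an example.

We have $N=\bigoplus_{w\mid p}N_w$, where $w$ runs over places of $F$. Put $f_w:=[F_w:\Q_p]$. Let $t_N$ denote the sum of the slopes of an isocrystal. For a $B$-stable subquotient $N'$ of $N_w$, put
\[
\rk N':=\dim_{K_0}(N')/df_w,\qquad\deg N':=t_N(N')/d.
\]
Then $0\leq\deg N'\leq f_w\rk N'$.

\begin{lem}\label{deg}
The number $\rk N'$ is an integer, and $\deg N'\equiv\pm\rk(N')\inv(B_w)\bmod\Z$. The sign depends only on the normalization of $\inv$.
\end{lem}

\begin{proof}
We may assume that $N'$ is isoclinic of slope $\nu$. Put $j:=\rk N'$. The algebra of $F_w$-linear endomorphisms of the isocrystal $N'$ is central simple over $F_w$, of degree $dj$ and invariant $\pm f_w\nu$. The commutant of $B_w$ in it has degree $j$ and invariant $\pm f_w\nu-\inv(B_w)$. Hence $j$ is an integer which kills this invariant. Since $\deg N'=jf_w\nu$, the assertion follows.
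\end{proof}

\subsection{Toral subalgebras}

In the rest of this section, $n$ is even in type D. Let $v$ be a finite place of $F^+$, and put $F_v:=F\otimes_{F^+}F_v^+$. A \emph{local $B$-space} at $v$ is the $v$-component of a $B$-space over $\Q_\ell$ if $v\mid\ell\neq p$, and of a polarized $B$-isocrystal if $v\mid p$. A polarized $B$-abelian variety $A$ gives a local $B$-space $R_v(A)$ at every $v$.

For a local $B$-space $R$, let $C(R)$ be the algebra of its $B$-linear endomorphisms (commuting with $\F$ if $v\mid p$), with the adjoint involution $\dagger$. It has one simple factor for each place $w\mid v$ of $F$ and, if $v\mid p$, each slope $\nu$ of $R_w$. The involution sends the factor $(w,\nu)$ to the factor $(w^*,1-\nu)$. So at most one factor is $\dagger$-stable.

A \emph{toral subalgebra} is a $\dagger$-stable \'etale $F_v$-subalgebra $M\subset C(R)$ which is free of rank $n$ over $F_v$ and free of rank $2$ over its fixed algebra $M^+$. Toral subalgebras exist. Indeed, on two factors exchanged by $\dagger$ take $M'\times M'^\dagger$, where $M'$ is maximal \'etale in one of them. On the stable factor take the $F_v$-algebra generated by a maximal torus of its unitary group.

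A toral subalgebra is maximal \'etale. Hence $R$ is free of rank $d$ over $M$ (over $M\otimes_{\Q_p}K_0$ if $v\mid p$). If $v\mid p$, each field factor of $M$ cuts out an isoclinic summand. For $a\in(M^+)^\times$, let $R\langle a\rangle$ be $R$ with the form $\psi(ax,y)$. Up to $B\otimes_FM$-linear isometry, it depends only on $a$ modulo norms from $M$.

\subsection{Invariants in type D}\label{invD}

Let $B$ be of type D, and write $M=M^+[\sqrt\theta]$. Put
\[
\delta(R):=\Nm_{M^+/F_v}(\theta)\in F_v^\times/F_v^{\times2}.
\]
This is the signed discriminant of the orthogonal involution on the stable factor of $C(R)$, or $1$ if there is no such factor. Hence it does not depend on $M$. For a $B$-space $V$ over $\Q$, let $\delta(V)\in F^\times/F^{\times2}$ be the signed discriminant of $\End_B(V)$.

\begin{lem}\label{loc}
Let $B$ be of any type, and let $M\subset C(R)$ be toral.
\begin{enumerate}
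\item Suppose that $v\nmid p$ and that $B$ is split above $v$. In type C there is only one local $B$-space of rank $n$ at $v$. In type A, and in type D with a given $\delta$, there are at most two, and $R\langle a\rangle\cong R$ if and only if $\eta_{M/M^+}(a)=1$.
\item In type D, suppose that $C(R)$ has a stable factor which is not split. Then $R\langle a\rangle\cong R$ for all $a$. Moreover, $M$ can be chosen so that $\eta_{M/M^+}\neq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): By Morita equivalence we are dealing with symplectic, hermitian or quadratic spaces. In the hermitian case, the twist by $a$ multiplies the determinant by $\Nm_{M^+/F_v^+}(a)$, and $\eta_{M/M^+}=\eta_{F_v/F_v^+}\circ\Nm_{M^+/F_v^+}$. In the quadratic case, it preserves the discriminant and multiplies the Hasse invariant by $\eta_{M/M^+}(a)$; see \cite[Theorem 4.3]{BCM}.

(ii): The stable factor corresponds to a skew-hermitian space over a $p$-adic or $\ell$-adic quaternion division algebra. Such spaces are classified by rank and discriminant \cite[Chapter 10, \S3]{Sch}, and the twist changes neither. An orthogonal basis gives a toral subalgebra whose part in this factor is a product of quadratic fields.
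\end{proof}

Now suppose that $B=H\otimes F$. Fix a supersingular elliptic curve $E$ with its principal polarization, and identify $\End^0(E)$ with $H$. If $v\mid\ell\neq p$, then $R=V_\ell E\otimes_{\Q_\ell}W$ for an $n$-dimensional quadratic space $W$ over $F_v$. Let $\epsilon(R)$ be the Hasse invariant of $W$, normalized to be $1$ for a sum of squares.

If $v\mid p$, the slope $1/2$ part of $R$ is $N(E)\otimes_{\Q_p}W'$ for a quadratic space $W'$. Let $W$ be the $n$-dimensional sum of $W'$ and a hyperbolic space, and let $R_{>1/2}$ be the part of slopes greater than $1/2$. We define $\epsilon(R)$ as the Hasse invariant of $W$ multiplied by $(-1)^{e(R)}$, where
\[
e(R):=\deg R_{>1/2}-\tfrac12f_v\rk R_{>1/2}.
\]
This is an integer by Lemma \ref{deg}. In both cases, scaling $\psi$ by $t$ multiplies $\epsilon(R)$ by the Hilbert symbol $(t,\delta(R))_v$.

\section{Liftings up to isogeny}\label{s3}

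\subsection{Reduction to filtrations}

\begin{dfn}
\begin{enumerate}
\item A polarized $B$-abelian variety over $k$ \emph{lifts up to isogeny} if it is isogenous, compatibly with $\iota$ and $\lambda$, to the special fiber of a polarized $B$-abelian scheme over a complete discrete valuation ring of characteristic $0$ with residue field $k$.
\item A place $w\mid p$ is \emph{exceptional} for a polarized $B$-isocrystal $N$ if $B$ is of type D, $B_w$ is not split, and the part of $N_w$ with slopes in $(0,1)$ is the direct sum of two isotropic $B$-stable subisocrystals of rank $1$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{lift}
A polarized $B$-abelian variety $A$ of rank $n$ over $k$ lifts up to isogeny if and only if $\ind(B)\mid n$ and $N(A)$ has no exceptional place.
\end{thm}

Let $K/K_0$ be a finite extension, and $\Fil\subset N_K$ a Lagrangian subspace. Then $\dim\Fil=t_N(N)$. So $\Fil$ is \emph{weakly admissible} if and only if
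\[
\Delta(N'):=\dim_K(\Fil\cap N'_K)-t_N(N')\leq0
\]
for every subisocrystal $N'$ of $N$.

\begin{prop}\label{fil}
Let $N$ be a polarized $B$-isocrystal of rank $n$, where $\ind(B)\mid n$. It has a weakly admissible $B$-stable Lagrangian over some $K$ if and only if it has no exceptional place.
\end{prop}

\begin{proof}[Proposition \ref{fil} $\Rightarrow$ Theorem \ref{lift}]
Suppose that a lifting exists. Its generic fiber descends to a subfield of $\C$, and the rational homology is a $B$-module of $F$-dimension $dn$. A simple $B$-module has $F$-dimension $d\ind(B)$, so $\ind(B)\mid n$. The Hodge filtration of the lifting is a weakly admissible $B$-stable Lagrangian. Hence there is no exceptional place.

Conversely, take $\Fil$ on $N(A)$ as in the proposition. It comes from a crystalline representation by \cite{CF}, and hence from a $p$-divisible group $X$ over $O_K$ by \cite[Corollary 2.2.6]{Ki}. By Tate's full faithfulness theorem, $\iota$ and $\lambda$ lift to an action of $B$ on $X$ up to isogeny and to a quasi-isogeny $X\to X^\vee$.

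Since $X_k$ is isogenous to $A[p^\infty]$, we may replace $A$ so that $A[p^\infty]=X_k$. By the Serre--Tate theorem, $X$ defines a formal abelian scheme over $O_K$. A positive multiple of $\lambda$ lifts to it, and so does a multiple of each element of $B$. The lifted polarization makes the formal scheme algebraizable.
\end{proof}

\subsection{Generic Lagrangians}

\begin{lem}\label{iso}
A $B$-stable Lagrangian is weakly admissible if $\Delta(N')\leq0$ for all $w\mid p$ and all isotropic $B$-stable subisocrystals $N'\subset N_w$.
\end{lem}

\begin{proof}
We have $\Delta(N'+N'')+\Delta(N'\cap N'')\geq\Delta(N')+\Delta(N'')$. Hence there is a smallest subisocrystal $N^+$ at which $\Delta$ attains its maximum. By uniqueness it is stable under $(B\otimes\Q_p)^\times$, and therefore under $B$. Duality gives $\Delta(N'^\perp)=\Delta(N')$, so $N^+\subset(N^+)^\perp$. Thus $N^+$ is isotropic, and $\Delta(N^+)=\sum_w\Delta(N^+_w)\leq0$.
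\end{proof}

We recall some facts on a quadratic space of dimension $2m$ over an algebraically closed field. Its Lagrangians form two irreducible families, and $U$, $U'$ lie in the same family if and only if $\dim U/(U\cap U')$ is even. Given a Lagrangian $U$, a generic member of one family meets $U$ trivially. Every member of the other family meets $U$ non-trivially, and a generic one meets it in a line. We call the latter family \emph{adverse} to $U$. An isotropic subspace of dimension less than $m$ lies in Lagrangians of both families, so it meets a generic member of either family trivially.

\begin{proof}[Proof of Proposition \ref{fil}]
First suppose that $w$ is exceptional. Let $L_1,L_2$ be the two summands of rank $1$, and $I$ the slope $0$ part of $N_w$. Then $L:=I\oplus L_1$ and $L':=I\oplus L_2$ are Lagrangian in $N_w$. Their degrees lie in $\frac12+\Z$ by Lemma \ref{deg}, and add up to $f_w$.

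Let $\Fil$ be a weakly admissible $B$-stable Lagrangian. For each of the $f_w$ embeddings $\tau$ inducing $w$, the family of $\Fil_\tau$ is adverse to exactly one of $L_\tau$ and $L'_\tau$. If the first case occurs $c$ times, then $c\leq\deg L$ and $f_w-c\leq\deg L'$. This forces $c=\deg L$, which is not an integer. So no such $\Fil$ exists.

Now suppose that there is no exceptional place. Let $s$ be a common denominator of the slopes. The sum of the kernels of $\F^s-p^{s\nu}$ over all slopes $\nu$ is a $\Q_{p^s}$-structure on $N$. The action of $B$, the form $\psi$ and all subisocrystals are defined over it. Let $\Omega$ be the algebraic closure of $\Q_p$ in $\overline{K}_0$, and decompose the resulting $B$-space over $\Omega$ as in \eqref{mor}.

We shall choose an irreducible component $Y$ of the $\Omega$-variety of $B$-stable Lagrangians. Since $K_0$ has infinite transcendence degree over $\Q_p$, there is a point $\Fil\in Y(\overline K_0)$ lying over the generic point of $Y$. It is defined over a finite extension of $K_0$. For every $\Omega$-subspace $U\subset W_\tau$, the dimension of $\Fil_\tau\cap U$ takes its generic value. Fix $w$ and put $f:=f_w$. We verify the condition of Lemma \ref{iso} for $N'\subset N_w$ of rank $j$.

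\textbf{Case 1. Type A.} The component $Y$ is given by integers $r_\tau=\dim\Fil_\tau$ with $r_\tau+r_{\tau^*}=n$. We choose them so that the $r_\tau$ for $\tau$ inducing $w$ differ by at most $1$ and have sum $\deg N_w$. If $w\neq w^*$, this is possible because $\deg N_w$ is an integer by Lemma \ref{deg} and $\ind(B)\mid n$, and the choice for $w$ gives one for $w^*$. If $w=w^*$, take $\{r_\tau,r_{\tau^*}\}=\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$.

The integers $r_\tau+j-n$ are all non-negative or all non-positive. Therefore
\[
\frac1d\dim(\Fil\cap N'_K)=\sum_\tau\max(0,r_\tau+j-n)=\max(0,\deg N_w-f(n-j)).
\]
The right-hand side is at most $\deg N'$, since $\deg N'\geq0$ and $\deg(N_w/N')\leq f(n-j)$.

\textbf{Case 2. Type C.} There is only one component. A generic Lagrangian in a symplectic space meets a given isotropic subspace trivially. Hence $\Delta(N')=-t_N(N')\leq0$.

\textbf{Case 3. Type D.} Here $n=2m$, and we must choose a family for each $\tau$. If $j<m$, then $\Fil\cap N'_K=0$ for any choice. It remains to consider the Lagrangian $B$-stable subisocrystals $L\subset N_w$. They fall into at most two classes, where $L$ and $L'$ are in the same class if $\rk L/(L\cap L')$ is even. If at most one class occurs, choose the families which are not adverse to it.

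Otherwise let $L$ and $L'$ have minimal degree in the two classes, and let $e$ and $e'$ be their degrees. Choose the family adverse to $L_\tau$ for $c$ embeddings, and the family adverse to $L'_\tau$ for the other $f-c$. The required condition is $c\leq e$ and $f-c\leq e'$. An integer $c\in[0,f]$ with this property exists if $\lfloor e\rfloor+\lfloor e'\rfloor\geq f$.

Put $I:=L\cap L'$. The isocrystals $L/I$ and $L'/I$ are dual to each other, of odd rank $i$. Hence
\[
e+e'=2\deg I+fi\geq f.
\]
By Lemma \ref{deg}, $e$ and $e'$ are both in $\Z$ or both in $\frac12+\Z$. So the choice can fail only if both are in $\frac12+\Z$, $i=1$ and $\deg I=0$. In that case $B_w$ is not split, $I$ has slope $0$, and $N_w/I^\perp$ has slope $1$. Moreover $I^\perp/I=L/I\oplus L'/I$, where both summands have rank $1$ and non-integral degree, hence slope in $(0,1)$. Then $w$ is exceptional, contrary to the assumption.
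\end{proof}

\subsection{Consequences}

\begin{cor}\label{grp}
If $B$ is commutative or of type C, then every polarized $B$-abelian variety lifts up to isogeny. A polarized abelian variety with an action of a finite group of order prime to $p$ lifts up to isogeny if and only if the representation on $V_\ell A$ is defined over $\Q$.
\end{cor}

\begin{proof}
In type C, $n$ is even and $\ind(B)\leq2$. This gives the first assertion. For the second, apply Theorem \ref{lift} to each simple factor of the rational group algebra. These factors are split at all places above $p$, so no place is exceptional.
\end{proof}

\begin{exa}\label{exm}
Let $F$ be a real quadratic field in which $p$ is inert, and $v'$ another finite place. Let $B_1$ and $B_2$ be the totally definite and the totally indefinite quaternion algebra over $F$ whose finite ramified places are $p$ and $v'$. Let $M/F$ be a CM quadratic extension which is split at $p$ and not at $v'$. Then $B_1\otimes_FM\cong B_2\otimes_FM$. By Lemma \ref{ht} below, this algebra acts on an abelian fourfold $A$ with slopes $1/4$ and $3/4$.

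The rank of $A$ is $2$ for both $B_i$. The place $p$ is exceptional for every polarization compatible with $B_1$, so $A$ does not lift with $B_1$. It does lift with $B_2$. However, no such lifting has complex multiplication, since it would be isogenous to the square of an abelian surface, and an abelian surface has no slope $1/4$.
\end{exa}

\section{A reciprocity law}\label{s4}

From now on, $V$ is a $B$-space of rank $n$ over $\Q$. Let $G$ be its group of $B$-linear similitudes. Let $\mu$ be the Hodge cocharacter, with weights $0$ and $1$, of a $B$-linear complex structure on $V\otimes\R$ which is polarized by $\psi$.

In this section $B$ is of type A. Then $G$ is connected, with simply connected derived group. By Steinberg's theorem, a polarized $B$-isocrystal $N$ of rank $n$ is of the form $(V\otimes K_0,b\sigma)$ with $b\in G(K_0)$. Let $\alpha(N)$ be the image of $\kappa_G(b)-\mu^\natural$ in $\pi_1(G)_\Gamma$, where $\kappa_G$ is the Kottwitz map.

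The reduced norm and the similitude character give
\[
\pi_1(G)=\{((a_\tau)_\tau,t)\mid a_\tau,t\in\Z,\ a_\tau+a_{\tau^*}=nt\}.
\]
Here $\mu^\natural=((r_\tau),1)$, where $(r_\tau)$ is the signature of $V$. Let $X$ be the subgroup $t=0$, which is the cocharacter group of the norm one torus of $F/F^+$. For any CM type $\Phi$, the map $(a_\tau)\mapsto\sum_{\tau\in\Phi}a_\tau$ induces $X_\Gamma\cong\Z/2$. Let $z\in\pi_1(G)_\Gamma$ be the image of the generator. Then $\alpha(N)\in\{0,z\}$.

\begin{lem}\label{zz}
We have $z\neq0$ if and only if $\eta_{F/F^+}^n$ is trivial on $\A^\times$.
\end{lem}

\begin{proof}
The kernel of $X_\Gamma\to\pi_1(G)_\Gamma$ is generated by the classes of $\gamma\mu^\natural-\mu^\natural$ for $\gamma\in\Gamma$. Since $r_\tau-r_{\tau^*}\equiv n\bmod2$, such a class equals $n\cdot\#(\gamma\Phi\setminus\Phi)\bmod2$. The character $\gamma\mapsto(-1)^{\#(\gamma\Phi\setminus\Phi)}$ is the composite of the transfer and $\eta_{F/F^+}$. By class field theory it corresponds to $\eta_{F/F^+}|_{\A^\times}$.
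\end{proof}

\begin{prop}\label{rec}
Let $A$ be a polarized $B$-abelian variety of rank $n$ over $\Fpbar$. Let $c(A)$ be the number of finite places $v\nmid p$ of $F^+$ with $R_v(A)\not\cong V_v$. Then $\alpha(N(A))=c(A)z$. The right-hand side is unchanged if the form on the Tate module is scaled by $t\in(\A_f^p)^\times$.
\end{prop}

\begin{proof}
The scaling multiplies $(-1)^{c(A)}$ by $\eta_{F/F^+}(t)^n$. So the last assertion follows from Lemma \ref{zz}, and we may ignore the trivialization of roots of unity.

Since $V$ exists, we have $\ind(B)\mid n$. By Theorem \ref{lift}, $A$ has a lifting up to isogeny. Embed its field of definition into $\C$, and let $V'$ be the first rational homology. It is a $B$-space of rank $n$, with some signature $(r'_\tau)$ and cocharacter $\mu'$. We have $V'_v\cong R_v(A)$ for $v\nmid p$.

Identify the $B$-modules $V'$ and $V$. The two forms differ by a symmetric element $u\in\End_B(V)$. At a finite place $v$, they are isometric if and only if $\Nrd(u)$ is a local norm from $F$. At the real place below $\tau$, the sign of $\Nrd(u)$ is $(-1)^{r'_\tau-r_\tau}$. Let $c_p$ be the number of $v\mid p$ with $V'_v\not\cong V_v$. The product formula gives
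\[
c(A)\equiv c_p+\sum_{\tau\in\Phi}(r'_\tau-r_\tau)\bmod2.
\]

Now we use \cite[Proposition 1.20]{RZ}. It states that, for an admissible pair $(b,\mu')$ in a group with simply connected derived group, the \'etale and the standard fiber functors differ by the class $\kappa_G(b)-\mu'^\natural$ in $H^1(\Q_p,G)$. This is the class of $V'\otimes\Q_p$. It comes from the isometry group, and its image in $\pi_1(G)_\Gamma$ is $c_pz$. Finally, $\mu'^\natural-\mu^\natural$ has image $\sum_{\tau\in\Phi}(r'_\tau-r_\tau)z$. Adding these two elements gives the assertion.
\end{proof}

The following consequence will be used in type D.

\begin{cor}\label{cmp}
Let $D$ be a quaternion algebra with a positive involution over a CM field $M$. Let $A$ and $A'$ be polarized $D$-abelian varieties of rank $1$ over $\Fpbar$. Then the number of finite places $u$ of $M^+$ which do not split in $M$ and satisfy $R_u(A)\not\cong R_u(A')$ is congruent modulo $2$ to
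\[
e(A,A'):=\sum_w\bigl(\deg N(A)_w-\deg N(A')_w\bigr).
\]
Here $w$ runs over one place of $M$ above each split place $u\mid p$.
\end{cor}

\begin{proof}
Apply Proposition \ref{rec} for $D$ to $A\times A'$ and to $A'\times A'$, with $V$ the homology of a lifting of the latter. We have $z\neq0$ because $n=2$. The places $u\nmid p$ account for the difference of the two numbers $c$.

Let $T$ be the norm one torus of $M/M^+$. The $D$-spaces $N(A)$ and $N(A')$ over $K_0$ are isometric, and the two Frobenius operators differ by some $y\in T(K_0)$. The difference of the two invariants $\alpha$ is the image of $\kappa_T(y)$. At a split place $u$, the component of $\kappa_T(y)$ in $\Z$ is the difference of the degrees, up to sign. At a non-split place $u$, its component in $\Z/2$ vanishes if and only if $R_u(A)\cong R_u(A')$.
\end{proof}

\section{Existence of abelian varieties, I}\label{s5}

Let $N$ be a polarized $B$-isocrystal of rank $n$. We say that $(V,N)$ is \emph{realizable} if there is a polarized $B$-abelian variety $A$ over $\Fpbar$ such that $H_1(A,\A_f^p)$ is similar to $V\otimes\A_f^p$ and $N(A)$ is similar to $N$. Put $R_v:=V_v$ for $v\nmid p$, and $R_v:=N_v$ for $v\mid p$.

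\subsection{Abelian varieties of rank one}

\begin{lem}\label{ht}
Let $D$ be a central simple algebra of degree $d$ over a CM field $M$, split at all places not above $p$. Let $N=\bigoplus_{w\mid p}N_w$ be an isocrystal with an action of $D\otimes\Q_p$. Assume that $N_w$ has dimension $d[M_w:\Q_p]$ and is isoclinic of slope $\nu_w\in[0,1]$, where $\nu_w+\nu_{\overline w}=1$. Then there is an abelian variety $A$ over $\Fpbar$ with $D\to\End^0(A)$ such that $N(A)\cong N$ compatibly with $D$.
\end{lem}

\begin{proof}
For a suitable $h>0$ there is $x\in O_M$, a unit away from $p$, with $\mathrm{ord}_w(x)=h\nu_w\,\mathrm{ord}_w(p)$ for all $w\mid p$. Then $\pi:=p^hx/\overline x$ is a Weil $p^{2h}$-number with slopes $\nu_w$. Let $A_\pi$ be the corresponding simple abelian variety \cite{Ta}, and put $A_1:=A_\pi\otimes_{\Q(\pi)}M$ in the isogeny category. Replacing $\pi$ by $\overline\pi$ if necessary, we may assume that $N(A_1)_w$ has slope $\nu_w$.

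By Tate's theorem, $D_1:=\End^0(A_\pi)\otimes_{\Q(\pi)}M$ is central simple over $M$, and its degree is the $M$-rank of $V_\ell A_1$. Hence $D_1$ is split away from $p$, and $D_{1,w}=\End_{M_w}(N(A_1)_w)$. Likewise $D_w=\End_{M_w}(N_w)$. These two algebras have the same invariant, since the slopes agree.

Therefore $D_1\cong M_a(D_0)$ and $D\cong M_{a'}(D_0)$ for one division algebra $D_0$. Write $A_1\sim A_0^a$ and put $A:=A_0^{a'}$. Then $N(A)\cong N$ as isocrystals with $M$-action. By the Skolem--Noether theorem, the isomorphism can be chosen $D$-linear.
\end{proof}

\subsection{The construction}\label{cons}

Here $B$ is of any type. In type D we assume that $\delta(N_v)=\delta(V_v)$ for all $v\mid p$.

\emph{Step 1.} Take a finite set $S$ of finite places of $F^+$ containing the places above $p$, those above which $B$ is not split, and those where the isometry group of $V$ is not quasi-split. For each $v\in S$ choose a toral subalgebra $M_v\subset C(R_v)$.

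We also put into $S$ a place $v_2\nmid p$ at which $B$ and the isometry group are split. Then $V_{v_2}$ is a sum of two isotropic $B$-submodules, and we choose $M_{v_2}$ so that $M_{v_2}^+$ is a field.

\emph{Step 2.} There is a CM field $M\supset F$ of degree $n$ over $F$ whose completion at each $v\in S$ is $M_v$, compatibly with the involutions.

In type A, Krasner's lemma and weak approximation give a totally real $M^+/F^+$ with completions $M_v^+$, and we put $M:=M^+F$. In types C and D, write $M_v=M_v^+[\sqrt{\theta_v}]$, where $\theta_v$ generates $M_v^+$. Let $P_v$ be the characteristic polynomial of $\theta_v$. At each real place take any monic $P_v$ of degree $n/2$ with distinct negative roots. Choose a monic $P\in F[x]$ close to all the $P_v$, and put $M:=F[x]/(P(x^2))$. In all cases $M^+$ is a field because of $v_2$.

In type D we impose one more condition. Let $\delta\in F^\times$ represent $\delta(V)$. It has sign $(-1)^{n/2}$ at every real place. Hence $(-1)^{n/2}P_v(0)=\delta y_v^2$ for some $y_v$, at all the places considered. We approximate the $y_v$ by $y\in F^\times$ and take $(-1)^{n/2}P(0)=\delta y^2$. Then every local $B$-space in which a completion of $M$ is toral has discriminant $\delta$.

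\emph{Step 3.} Put $D:=B\otimes_FM$, with the positive involution induced by $*$ and complex conjugation. It is split away from $p$. Indeed, this is clear outside $S$, and for $v\in S$ with $v\nmid p$ it acts on $V_v$, which has rank $d$ over $M_v$. Lemma \ref{ht} gives an abelian variety $A$ with $D$-action and $N(A)\cong N$. By \cite[Lemma 9.2]{Ko}, it has a polarization $\lambda_0$ inducing the given positive involution on $D$.

\emph{Step 4.} For every finite $v$ there is $a_v\in(M_v^+)^\times$ with $R_v(A)\langle a_v\rangle\cong R_v$.

For $v\in S$, the two sides are isomorphic as $D$-modules or as $D$-isocrystals. The two forms then differ by a symmetric element of the commutant $M_v$ of $D$, which we take as $a_v$.

Let $v\notin S$. If $B$ is of type C, or if some place of $M^+$ above $v$ does not split in $M$, use Lemma \ref{loc} (i). Otherwise $R_v(A)$ is hyperbolic. Since $V_v$ is quasi-split of the same rank, and of the same discriminant in type D, it is hyperbolic too. So $a_v=1$ works.

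For almost all $v$, both sides contain self-dual lattices over a split maximal order, and these lattices are isometric. There we take $a_v=1$. Thus $a=(a_v)$ is an id\`ele of $M^+$ with $a_\infty=1$. The same remark shows that isometries at all $v\nmid p$ give an isometry over $\A_f^p$. Put $\eta:=\eta_{M/M^+}$, and call $\eta(a)$ the \emph{sign of the construction}.

\begin{prop}\label{sgn}
\begin{enumerate}
\item If $\eta(a)=1$, or if $\eta$ is non-trivial on $\A^\times$, then $(V,N)$ is realizable.
\item If $\eta(a)=-1$, there are a place $v_0\notin S$ and a polarization of $A$ compatible with $D$ such that $R_v(A)\cong R_v$ for all $v\neq v_0$. At $v_0$ the two spaces are isometric in type C, and not isometric in types A and D.
\end{enumerate}
\end{prop}

\begin{proof}
(i): If $\eta(a)=1$, then $a$ is the product of an id\`elic norm from $M$ and some $x\in(M^+)^\times$. The element $x$ is totally positive because $a_\infty=1$. So $\lambda_0\circ x$ is a polarization, and it realizes $(V,N)$. If $\eta(a)=-1$ and $\eta|_{\A^\times}\neq1$, take $t\in(\A_f^p)^\times$ with $\eta(t)=-1$, and replace $a$ by $ta$.

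(ii): Take a place $u_0$ of $M^+$ which is inert in $M$ and lies above some $v_0\notin S$. Multiply $a$ by a uniformizer at $u_0$ and argue as in (i). The assertion at $v_0$ follows from Lemma \ref{loc} (i).
\end{proof}

\subsection{Types A and C}

\begin{thm}\label{exAC}
In type C, every pair $(V,N)$ is realizable. In type A, it is realizable if and only if $\alpha(N)=0$.
\end{thm}

\begin{proof}
Type C follows from Proposition \ref{sgn}. In type A, the necessity follows from Proposition \ref{rec}.

Conversely, suppose that $\alpha(N)=0$. On $\A^\times$ we have $\eta=\eta_{F/F^+}^n$. If $z=0$, we conclude by Lemma \ref{zz} and Proposition \ref{sgn} (i). If $z\neq0$ and $\eta(a)=-1$, then Proposition \ref{sgn} (ii) gives $A$ with $N(A)\cong N$ and $c(A)=1$. This contradicts Proposition \ref{rec}. Hence $\eta(a)=1$, and $(V,N)$ is realizable.
\end{proof}

\section{Existence of abelian varieties, II}\label{s6}

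In this section, $B$ is a totally definite quaternion algebra over $F$, so $n$ is even. Let $\eta_V$ be the character of $F(\sqrt{\delta(V)})/F$.

\subsection{Necessary conditions}

\begin{prop}\label{necD}
Let $A$ be a polarized $B$-abelian variety of rank $n$ over $\Fpbar$.
\begin{enumerate}
\item There is $\delta\in F^\times$ with $\delta(R_v(A))=\delta$ for all finite $v$.
\item If $B=H\otimes F$, then $\prod_{v\nmid\infty}\epsilon(R_v(A))=1$.
\end{enumerate}
\end{prop}

\begin{proof}
By Tate's theorem, $\End^0_B(A)\otimes\Q_\ell$ is the commutant in $\End_B(V_\ell A)$ of a sufficiently divisible power of Frobenius, which is a semisimple similitude. Hence the unitary group of $\End^0_B(A)$ has the same rank as the isometry group of $V_\ell A$. A maximal torus of it generates an $F$-algebra $M=M^+[\sqrt\theta]$ which is toral at every place. Now (i) holds with $\delta=\Nm_{M^+/F}(\theta)$.

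For (ii), note that $M$ is a product of CM fields by the positivity of the Rosati involution. Let $W_0$ be $M$ with the totally positive definite quadratic form $\Tr_{M/F}(x\overline x)$, and put $A':=E\otimes W_0$. Both $A$ and $A'$ are products of abelian varieties of rank $1$ over the factors of $B\otimes_FM$.

The places of $M^+$ which split in $M$ contribute hyperbolic summands to the quadratic spaces of Section \ref{invD}. Hence the space attached to $R_v(A)$ is the twist of $W_{0,v}$ by some $a_v\in(M_v^+)^\times$. The element $a_v$ fails to be a norm exactly at the non-split $u\mid v$ with $R_u(A)\not\cong R_u(A')$.

The Hasse invariants of $W_0$ at the finite places have product $1$. By the formula used in Lemma \ref{loc} (i) and by Corollary \ref{cmp}, the Hasse invariants of the twists have product $(-1)^{e(A,A')}$. Here $e(A,A')$ is summed over the factors of $M$. Since $A'$ is supersingular, $e(A,A')\equiv\sum_{v\mid p}e(R_v(A))\bmod2$. This proves (ii).
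\end{proof}

\subsection{Type D}

\begin{thm}\label{exD}
The pair $(V,N)$ is realizable if and only if the following hold:
\begin{enumerate}
\item $\delta(N_v)=\delta(V_v)$ for all $v\mid p$,
\item if $B\cong H\otimes F$ and $\eta_V$ is trivial on $\A^\times$, then $\prod_{v\nmid\infty}\epsilon(R_v)=1$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $A$ realizes $(V,N)$. The element $\delta$ of Proposition \ref{necD} agrees with $\delta(V)$ modulo squares at almost all places, hence globally. This gives (i). Under the hypotheses of (ii), the product is unchanged by similitudes, so (ii) follows from Proposition \ref{necD} (ii).

Conversely, assume (i) and (ii), and perform the construction of Section \ref{cons}. On $\A^\times$ we have $\eta=\eta_V$. By Proposition \ref{sgn} (i), we may assume that this restriction is trivial. Let $\Sigma\subset S$ be the set of places at which $B$ and $H\otimes F$ are not isomorphic. The stable factor of $C(R_v)$, if it exists, is non-split exactly when $v\in\Sigma$.

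\textbf{Case 1. $\Sigma$ is empty.} If the sign were $-1$, Proposition \ref{sgn} (ii) and condition (ii) would contradict Proposition \ref{necD} (ii). So the sign is $1$.

\textbf{Case 2. $C(R_v)$ has a stable factor for some $v\in\Sigma$.} Choose $M_v$ as in Lemma \ref{loc} (ii). Then $a_v$ may be replaced by any element of $(M_v^+)^\times$, so we can arrange that $\eta(a)=1$.

In the remaining cases, every $v\in\Sigma$ lies above $p$, and $N_v$ has no slope $1/2$. It suffices to find a second construction with the opposite sign. For a polarized $D$-abelian variety $A'$ of rank $1$, let $j(A')$ be the sum of the following two numbers:
\begin{itemize}
\item the number of places $u$ of $M^+$ above $S$, not split in $M$, with $R_u(A')\not\cong R_u$ as $D$-spaces,
\item the number of $v\notin S$ with $R_v(A')\not\cong R_v$ as $B$-spaces.
\end{itemize}
By Lemma \ref{loc} (i) and Corollary \ref{cmp}, we have
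\begin{equation}\label{sg}
\eta(a)=(-1)^{j(A)}=(-1)^{j(A')+e(A,A')}.
\end{equation}

\textbf{Case 3. $[M_w:F_v]$ is odd for some $w\mid v\in\Sigma$.} We have $w\neq\overline w$, since $\nu_w\neq1/2$. Compose the embedding of $M_v$ into $C(N_v)$ with complex conjugation on the factor $M_w\times M_{\overline w}$. The new construction gives an abelian variety $A'$ with the slopes at $w$ and $\overline w$ exchanged, and it does not change the function $j$. By Lemma \ref{deg},
\[
\tfrac12e(A,A')=\pm[M_w:F_v]\,f_v(\nu_w-\tfrac12)\equiv[M_w:F_v]\bigl(\inv(B_v)-\tfrac12f_v\bigr)\equiv\tfrac12\bmod\Z.
\]
So the two signs are opposite by \eqref{sg}.

\textbf{Case 4. All these degrees are even.} Then $D\cong H\otimes M$. Hence $A':=E\otimes M$ is a supersingular $D$-abelian variety of rank $1$. Give it a compatible polarization $\lambda_1$, and put $C:=\End_B^0(A')$. We have $C\otimes_FF_v=C(R_v(A'))$ for every finite $v$.

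We shall use the following approximation twice. Fix a Rosati involution on $C$, and toral subalgebras at finitely many places including $v_2$, where the fixed algebra is to be a field. Approximate regular skew generators of these subalgebras by a skew element of $C$. It generates a CM field of degree $n$ over $F$. Its completions are conjugate to the given subalgebras by local isometries, because the conjugacy class of the centralizer of a regular semisimple element is locally constant.

Fix $v_1\in\Sigma$. By Lemma \ref{loc} (ii) and this approximation for $\lambda_1$, there is a CM field $L\subset C$ such that some place $u_1\mid v_1$ of $L^+$ does not split in $L$. Take also a place $u_0$ of $L^+$ which is inert in $L$ and lies above some $v_0\notin S$. There is a totally positive $x\in L^+$ which fails to be a local norm exactly at $u_0$ and $u_1$. Put $\lambda_2:=\lambda_1\circ x$. By Lemma \ref{loc}, the local $B$-spaces of $(A',\lambda_1)$ and $(A',\lambda_2)$ are isometric at every finite place except $v_0$, and not at $v_0$.

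For $v\in S$, transport $M_v$ by such an isometry. Applying the approximation for $\lambda_2$, we obtain a CM field $M'\subset C$ with isomorphisms $M'_v\cong M_v$ for $v\in S$. Under these, $(A',\lambda_2,M')$ and $(A',\lambda_1,M)$ have isomorphic local spaces at all $v\in S$. The discriminant is unchanged, so $M'$ satisfies the requirements of Step 2.

Perform the construction with $M'$, and compute its sign by \eqref{sg} using $(A',\lambda_2)$. The term $e$ and the contribution of $S$ to $j$ are the same as for $M$ and $(A',\lambda_1)$. The contribution of the places outside $S$ changes only at $v_0$. Hence the sign is reversed.
\end{proof}

\section{Rapoport--Zink integral models}\label{s7}

\subsection{Non-emptiness of strata}

Let $p$ be odd. Fix a $*$-stable order of $B$ which is maximal at $p$, a self-dual multichain $\mathcal L$ of lattices in $V\otimes\Q_p$, and a sufficiently small compact open subgroup $K^p\subset G(\A_f^p)$. Fix also an isomorphism $\C\cong\overline\Q_p$.

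Let $\sS$ be the moduli scheme of \cite[Definition 6.9]{RZ}. It classifies polarized $\mathcal L$-sets of abelian varieties up to prime-to-$p$ isogeny which satisfy the determinant condition, together with a $K^p$-class of similitudes $H_1(A,\A_f^p)\cong V\otimes\A_f^p$. Let $\sS^{\mathrm{loc}}$ be the closure of its generic fiber.

By a \emph{local object} we mean a polarized $\mathcal L$-set $(X_\Lambda)$ of $p$-divisible groups over $\Fpbar$ as in \cite[Definition 3.21]{RZ}. In other words, it is an $\Fpbar$-point of some Rapoport--Zink space for these data, with the framing forgotten.

\begin{thm}\label{naive}
A local object with isocrystal $N$ arises from a point of $\sS(\Fpbar)$ if and only if $(V,N)$ satisfies the condition of Theorem \ref{i2}.
\end{thm}

\begin{proof}
A point of $\sS(\Fpbar)$ realizes $(V,N)$. Conversely, let $A$ realize $(V,N)$. The similitude $N(A)\cong N$ gives quasi-isogenies $A[p^\infty]\to X_\Lambda$. Each of them is induced by a unique $p$-power quasi-isogeny $A\to A_\Lambda$. Equip $(A_\Lambda)$ with the induced $B$-action, homogeneous polarization and level structure. The remaining conditions in the definition of $\sS$ involve only the $p$-divisible groups, so they hold.
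\end{proof}

In particular, this determines the non-empty Newton strata and central leaves of $\sS$.

\subsection{Ramified unitary groups}

Let $B=F$, $n=2m$, $v_i$ and $\{r_i,s_i\}$ be as in Theorem \ref{i4}. Choose $\varpi_i$ with $\overline\varpi_i=-\varpi_i$. Assume that $V_{v_i}$ contains a lattice $\Lambda_i$ with $\Lambda_i^\vee=\varpi_i^{-1}\Lambda_i$. Let $\mathcal L$ be the multichain generated by the $\Lambda_i$.

The scheme $\sS$ is \'etale locally isomorphic to its naive local model \cite[Theorem 2.2]{Pa}, which is a product over $i$. We recall the structure of the $i$-th factor from \cite{PR} and \cite[Theorem 1.3]{Sm}. Its special fiber is stratified by $\rho_i\in\{0,\dots,m\}$. The parity of $\rho_i$ is locally constant, since it records a component of an orthogonal Grassmannian. A point lies in the closure of the generic fiber if and only if
\begin{equation}\label{flat}
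\rho_i\leq s_i\quad\text{and}\quad\rho_i\equiv s_i\bmod2.
\end{equation}

\begin{thm}\label{unit}
\begin{enumerate}
\item A tuple $(\rho_i)\in\{0,\dots,m\}^g$ occurs on $\sS(\Fpbar)$ if and only if $\sum\rho_i\equiv\sum s_i\bmod2$.
\item The parities of the $\rho_i$ divide the geometric special fiber into $2^{g-1}$ non-empty open and closed subschemes. Up to nilpotents, each of them is the geometric special fiber of the flat model for a space $V'$ with $V'\otimes\A_f\cong V\otimes\A_f$ and $s'_i\in\{m-1,m\}$.
\item The scheme $\sS$ is topologically flat if and only if $g=1$ and $r_1-s_1\leq2$.
\end{enumerate}
\end{thm}

\begin{proof}
(i): Put $W:=W(\Fpbar)$, and choose $u_i\in W^\times$ with $(u_i\varpi_i)^2=-p$. The Dieudonn\'e module of a local object can be identified with $\bigoplus\Lambda_i\otimes W$. Its Frobenius is $b\sigma$, where $b_i=u_i\varpi_ig_i$ and $g_i$ is an isometry. By the Cartan decomposition, $g_i$ lies in the double coset, under the stabilizer of $\Lambda_i\otimes W$, of
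\[
\mathrm{diag}\bigl(\varpi_i^{(\rho_i)},1^{(n-2\rho_i)},(\overline\varpi_i^{-1})^{(\rho_i)}\bigr).
\]
Here the exponents in parentheses denote multiplicities. Conversely, these diagonal elements define a local object for every tuple $(\rho_i)$.

The stabilizer acts on $\Lambda_i/\varpi_i\Lambda_i$ through a symplectic group. Hence $\det g_i\equiv(-1)^{\rho_i}$, and $\det(b_i)/p^m\equiv(-1)^{m+\rho_i}\bmod\varpi_i$. The determinant divided by the $m$-th power of the similitude factor maps $G$ to the norm one torus of $F/F^+$. The Kottwitz map of this torus at $v_i$ is the reduction modulo $\varpi_i$, with values in $\{\pm1\}$.

So the component of $\kappa_G(b)$ in $\Z/2$ at $v_i$ is $m+\rho_i$, while that of $\mu^\natural$ is $m-s_i$. Therefore $\alpha(N)=\sum_i(\rho_i-s_i)z$. Since $n$ is even, $z\neq0$ by Lemma \ref{zz}. Now apply Theorem \ref{naive}.

(ii): The first assertion follows from (i). Given one of these subschemes, choose $s'_i\in\{m-1,m\}$ with the parity of $\rho_i$. Since $\sum s'_i\equiv\sum s_i\bmod 2$, there is a hermitian space $V'$ with signatures $\{n-s'_i,s'_i\}$ and with the same finite localizations as $V$. In characteristic $p$ the determinant condition does not depend on the signatures, because every $v_i$ is ramified. Hence the moduli problems for $V$ and $V'$ agree over $\Fpbar$. The assertion now follows from \eqref{flat} for $V'$.

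(iii): If $g\geq2$, then by (i) there are points with $\rho_i\not\equiv s_i\bmod 2$ for $i=1,2$. These are not in $\sS^{\mathrm{loc}}$. If $g=1$, then by (i) and \eqref{flat} all points lie in $\sS^{\mathrm{loc}}$ if and only if $s_1\geq m-1$.
\end{proof}

\begin{cor}\label{gu22}
If $F^+=\Q$ and the signature is $(2,2)$, then $\sS=\sS^{\mathrm{loc}}$. This scheme is flat and regular, and its supersingular locus consists of the neutral basic locus alone.
\end{cor}

\begin{proof}
By \cite[Proposition 3.3]{Oki}, the naive local model is the disjoint union of a flat regular scheme and the locus $\rho_1=1$. By \cite[Proposition 2.10]{Oki}, the non-neutral basic points have $\rho_1=1$. By Theorem \ref{unit} (i), no point of $\sS$ has $\rho_1=1$.
\end{proof}

\begin{rem}\label{err}
Here is a direct check that the non-neutral basic locus is empty. Let $A$ be a supersingular point, and embed $F$ into $\End^0(E)$. Then $\Hom_F^0(E,A)$ is a positive definite hermitian space of dimension $4$. At $\ell\neq p$ it is similar to $V_\ell$, and at $p$ it is similar to the space $C_b$ of \cite{Oki}. Similar spaces of even dimension have the same determinant, and a space of signature $(2,2)$ has positive determinant. By the product formula, $C_b$ has the determinant of $V_p$. So $C_b$ is split, which means that $b$ is neutral.

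The non-emptiness in \cite[Proposition 8.4]{Oki} is deduced from \cite[Proposition 8.6 (ii)]{Oki}. The proof of the latter uses a polarized supersingular abelian surface whose local invariants differ from those of $V$ at $p$ only. The same product formula shows that no such surface exists.
\end{rem}

\begin{rem}
The non-neutral Rapoport--Zink space described in \cite[Theorem 1.7]{Oki} does occur over larger fields. Take $g=2$ and both signatures equal to $(2,2)$. By Theorem \ref{unit} and \cite[Proposition 3.3]{Oki}, the complement of $\sS^{\mathrm{loc}}$ is the locus $\rho_1=\rho_2=1$. It is non-empty, and smooth of dimension $6$ over $\mathbb F_p$. By Theorem \ref{naive}, its basic locus is non-empty, and its local objects are the pairs of non-neutral ones.
\end{rem}

\end{document}
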